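\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\Hb}{\mathcal H}
\newcommand{\HI}{\mathcal{HI}}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\Push}{\mathcal P}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\bX}{\bar X}
\newcommand{\ext}{\mathsf{\Lambda}}
\newcommand{\BNS}{\operatorname{BNS}}
\newcommand{\Aut}{\operatorname{Aut}}
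\newcommand{\Stab}{\operatorname{Stab}}

\title[Finite generation for handlebody groups]{Finite generation in the double Johnson filtration of the handlebody group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the intersection of the handlebody group with the Torelli group is finitely generated in genus at least three, and we compute its rational abelianization. We then consider the double Johnson filtration, in the sense of Habiro and Vera, which is determined by the handlebody. In genus at least four we decide which of its terms are finitely generated. In particular, in these genera the handlebody group meets every term of the usual Johnson filtration in a finitely generated group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subgroup of the mapping class group inherits a filtration from its action on the fundamental group of the surface. The terms of this filtration usually have infinite index, so nothing guarantees that they are finitely generated.

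For the whole mapping class group $\M$ of a surface $\Sigma$ of genus $g$ with one boundary component, much is known. Johnson proved that the Torelli group $\I$ is finitely generated for $g\geq 3$ \cite{J83}, and he computed its abelianization \cite{J85}. Ershov and He \cite{EH} and Church, Ershov and Putman \cite{CEP} obtained finite generation for the deeper terms $J_n\M$ of the Johnson filtration, when $g$ is large with respect to $n$.

Now regard $\Sigma$ as the complement of a disk in the boundary of a handlebody $V$. Let $\Hb\subset\M$ be the handlebody group, and let $\HI=\Hb\cap\I$ be the \emph{handlebody Torelli group}. The action on $\pi_1(V)$ gives an exact sequence
\begin{equation}\label{eq:ext}
1\longrightarrow \T\cap\I\longrightarrow\HI\longrightarrow \mathrm{IA}_g\longrightarrow 1,
\end{equation}
where $\T$ is the twist group of $V$. The quotient $\mathrm{IA}_g$ is finitely generated by a theorem of Magnus \cite{Mag}, whereas McCullough showed that twist groups are not \cite{McC}. Morita determined the image of $\HI$ under the first Johnson homomorphism \cite{Mor}, Pitsch gave generators for $\T\cap\I$ \cite{Pit}, and Omori proved that $\HI$ is the normal closure in $\Hb$ of one bounding pair map \cite{Omo}. See \cite{Hol} for recent work on the abelian quotients and the cohomology of $\HI$. To our knowledge, it has remained open whether $\HI$ is finitely generated. In this paper we settle this problem, together with its analogue for the deeper terms in genus at least four.

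\subsection{A double filtration for the handlebody group}
Habiro and Vera \cite{HV}, building on \cite{HM}, filter a group by two normal subgroups at once. This produces Johnson filtrations indexed by $\mathbb N^2$, and bigraded Johnson homomorphisms. Their two subgroups of $K=\pi_1(\Sigma)$ come from the two sides of a Heegaard splitting. We have only one handlebody, so we apply their construction to $\bX=\ker(K\to\pi_1(V))$ and to $K$ itself. We obtain a family $(\Hb_{m,n})_{m,n\geq0}$ of normal subgroups of $\Hb$ with
\[
\Hb_{0,1}=\HI,\qquad \Hb_{1,0}=\T\cap\I,\qquad \Hb_{0,n}=\Hb\cap J_n\M
\]
(see Proposition~\ref{leading}). Thus the two directions of the filtration separate the two ends of \eqref{eq:ext}.

\subsection{The handlebody Torelli group}
To a nonseparating curve $c$ we associate a subgroup $\B(c)$ of $\I$, made of braids on two strands in the surface cut along $c$. For $g\geq3$ we show that $\B(c)$ is finitely generated, and that
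\[
\HI=\big\langle \B(D_1),\dots,\B(D_g)\big\rangle
\]
for any cut system $D_1,\dots,D_g$ of $V$. Hence \emph{$\HI$ is finitely generated for $g\geq3$} (see Theorem~\ref{main}). This fails for $g=2$. The main step is that the group on the right does not change under handle slides (see Theorem~\ref{slide}).

For $g\geq 3$ we also obtain
\[
H_1(\HI;\Q)\simeq\big(\ext^3A\oplus(\ext^2A\otimes B)\oplus(A\otimes\ext^2B)\big)\otimes\Q ,
\]
where $A$ is the Lagrangian subgroup of $H_1(\Sigma)$ defined by $V$ and $B$ is a Lagrangian complement (see Theorem~\ref{abel}). The three summands are the targets of the double Johnson homomorphisms $\tau_{2,-1}$, $\tau_{1,0}$ and $\tau_{0,1}$ of \cite{HV}.

\subsection{The other terms}
For $g\geq4$ we prove that
\[
\Hb_{m,n}\ \text{is finitely generated}\quad\Longleftrightarrow\quad m=0
\]
(see Theorems~\ref{row} and~\ref{column}). In particular $\Hb\cap J_n\M$ is finitely generated for every $n$, with no condition relating $g$ and $n$. We do not settle the case $g=3$, $m=0$, $n\geq2$.

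Our treatment of the commutator subgroup of $\HI$ follows the method of \cite{EH,CEP}. It uses the Bieri--Neumann--Strebel invariant, and it moves characters into general position. The negative result for $m\geq1$ is close to the work of Habiro and Massuyeau on the twist group \cite{HM2}.

\subsection{Organization of the paper}
Section~\ref{sec2} introduces the double filtration and recalls the results that we use. Section~\ref{sec3} studies the groups $\B(c)$; no handlebody is involved there. Section~\ref{sec4} contains the finite generation of $\HI$ and the computation of its rational abelianization. The remaining terms are treated in Section~\ref{sec5}.

\section{Double Johnson filtration for the handlebody group}\label{sec2}

\subsection{Preliminaries and notations}\label{prelim}
We write $[x,y]=xyx^{-1}y^{-1}$, and $\Gamma_kG$ for the lower central series of a group $G$. If $h$ is an automorphism of $G$, we set $[h,x]=h(x)x^{-1}$. The Dehn twist about $c$ is denoted by $t_c$. We use \cite{FM} for the Birman exact sequences, for cutting and capping, and for the change of coordinates principle.

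Throughout, $g\geq2$ and $H=H_1(\Sigma;\Z)$. A \emph{knob} is a subsurface of $\Sigma$ of genus one with connected boundary. A \emph{meridian} is a simple closed curve in $\Sigma$ which bounds a disk in $V$. A \emph{cut system} is a family of $g$ disjoint meridians with connected complement.

We view $\Sigma$ as a disk $\Sigma_0$ with $g$ holes in a row, to which knobs $E_1,\dots,E_g$ are attached. Each $E_i$ contains a meridian $D_i$ and a longitude meeting $D_i$ once. Joined to a base point on $\partial\Sigma$, these curves give a basis $x_i,y_i$ of $K$, and $\bX$ is the normal closure of the $x_i$. Their classes $a_i,b_i$ form a symplectic basis of $H$. Let $A$ and $B$ be the spans of the $a_i$ and of the $b_i$.

We need the following classical facts.
\begin{enumerate}
\item[(H1)] The map $\Hb\to\Aut(K/\bX)$ is onto, and its kernel $\T$ is generated by the twists about meridians \cite{Gri,Luft}. The group $\T$ acts trivially on $\bX/[\bX,\bX]$, see \cite[Section~4.1]{HV}.
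\item[(H2)] The image of $\Hb$ in $\mathrm{Sp}(H)$ is the stabilizer $\mathrm{Sym}(g,\Z)\rtimes\mathrm{GL}(g,\Z)$ of $A$, see \cite[Section~4.1]{HV}.
\item[(H3)] Any two cut systems are related by isotopies and handle slides in $\Sigma$, see \cite[Sections~2 and~7]{OS}.
\end{enumerate}
These facts are often stated for $\partial V$ rather than for $\Sigma$. For (H1), note that the additional elements of $\T$ push the removed disk along loops in $\bX$, so they are products of twists about meridians. For (H3), note that an isotopy across the removed disk is a composition of $2g-2$ handle slides.

Let $\tau\colon\I\to\ext^3H$ be the first Johnson homomorphism \cite{J80}. It is $\M$-equivariant and it vanishes on twists about separating curves. If $\gamma$, $\gamma'$ and the boundary of a knob $E$ bound a pair of pants outside $E$, and if $a,b$ is a symplectic basis of $H_1(E)$, then
\begin{equation}\label{eq:bp}
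\tau(t_\gamma t_{\gamma'}^{-1})=\pm\, a\wedge b\wedge[\gamma].
\end{equation}
We set $U=A\wedge\ext^2H=\ext^3A\oplus(\ext^2A\otimes B)\oplus(A\otimes\ext^2B)$.

\subsection{The filtration and its leading terms}
Let $(K_{m,n})$ be the double lower central series of the triple $(K;\bX,K)$, as in \cite[Section~3.1]{HV}. Thus $K_{0,0}=K$, and for $m,n\geq1$
\[
K_{m,0}=\Gamma_m\bX,\qquad K_{0,n}=\Gamma_nK,\qquad K_{m,n}=[\bX,K_{m-1,n}]\,[K,K_{m,n-1}].
\]
Set
\[
\Hb_{m,n}=\{h\in\Hb\mid [h,\bX]\subset K_{m+1,n},\ [h,K]\subset K_{m,n+1}\}.
\]
By \cite[Sections~2.6 and~3.4]{HV}, these are normal subgroups of $\Hb=\Hb_{0,0}$ which decrease in each index, and
\begin{equation}\label{eq:filt}
[\Hb_{m,n},\Hb_{m',n'}]\subset\Hb_{m+m',n+n'}.
\end{equation}

\begin{proposition}\label{leading}
We have $\Hb_{0,n}=\Hb\cap J_n\M$ for $n\geq1$, and $\Hb_{1,0}=\T\cap\I$.
\end{proposition}

\begin{proof}
Write $K=\bX\rtimes F$ with $F=\langle y_1,\dots,y_g\rangle$. An induction on $n$ gives $\Gamma_{n+1}K=K_{1,n}\cdot\Gamma_{n+1}F$. Hence $\bX\cap\Gamma_{n+1}K=K_{1,n}$. If $h\in\Hb\cap J_n\M$, then $[h,\bX]\subset\bX\cap\Gamma_{n+1}K$, which proves the first equality.

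If $h\in\T\cap\I$, then $[h,K]\subset\bX\cap\Gamma_2K=K_{1,1}$, and $[h,\bX]\subset K_{2,0}$ by (H1). The opposite inclusion is clear.
\end{proof}

\subsection{The Bieri--Neumann--Strebel invariant}
Let $G$ be a finitely generated group. We denote by $\BNS(G)$ the set of nonzero homomorphisms $\chi\colon G\to\R$ such that the elements with $\chi\geq0$ span a connected subgraph of the Cayley graph. This set does not depend on the finite generating set, and it is invariant under $\Aut(G)$.

\begin{theorem}[\cite{BNS}]\label{bns}
A subgroup $L\supset[G,G]$ is finitely generated if and only if every nonzero homomorphism $G\to\R$ vanishing on $L$ belongs to $\BNS(G)$.
\end{theorem}

\begin{lemma}[\cite{EH}]\label{crit}
Let $g_1,\dots,g_r$ generate $G$, and let $\chi\colon G\to\R$ be a homomorphism with $\chi(g_1)\neq0$. Suppose that for each $i\geq2$ there is $j<i$ such that $\chi(g_j)\neq0$ and $[g_j,g_i]\in\langle g_1,\dots,g_{i-1}\rangle$. Then $\chi\in\BNS(G)$.
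\end{lemma}

\section{Braid subgroups of the Torelli group}\label{sec3}

\subsection{Definitions}
Let $E$ be a knob. We denote by $\Push(E)$ the group of mapping classes which are supported outside $E$ and become trivial when $E$ is replaced by a disk. It is the fundamental group of the unit tangent bundle of the resulting surface, with central fiber $\langle t_{\partial E}\rangle$. We have $\Push(E)\subset\I$. A simple loop lifts to an element $t_\gamma t_{\gamma'}^{-1}$ as in \eqref{eq:bp}, which we call the \emph{push of $E$} along this loop.

Let $c$ be a nonseparating simple closed curve, and let $\Stab(c)$ be the stabilizer in $\M$ of $c$ with an orientation. Cut $\Sigma$ along $c$, and cap the two new boundary circles by disks with centers $p_1,p_2$. We obtain a surface $S_c$ of genus $g-1$ with one boundary component. Set
\[
\hB(c)=\ker\big(\Stab(c)\to\M(S_c)\big),\qquad \B(c)=\hB(c)\cap\I .
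\]
Both groups are normal in $\Stab(c)$. By the Birman exact sequence we have a central extension
\[
1\longrightarrow\langle t_c\rangle\longrightarrow\hB(c)\longrightarrow P_2(S_c)\longrightarrow1,
\]
where $P_2(S_c)$ is the pure braid group on the points $p_1,p_2$.

A knob $E\supset c$ corresponds to a disk $\Delta\subset S_c$ containing $p_1$ and $p_2$. Fix one, and let $\pi=\pi_1(S_c)$. Join the base point to $p_1$ and $p_2$ by paths which agree outside $\Delta$. The two strands of $f\in\hB(c)$ then define its \emph{tracks} $(\gamma_1,\gamma_2)\in\pi\times\pi$, and we set
\[
\delta(f)=[\gamma_1]-[\gamma_2]\in H_1(S_c).
\]
When $c=D_1$ and $E=E_1$, the quotient of $K$ by the normal closure of $x_1$ is $\pi*\langle y_1\rangle$. With suitable conventions, $f$ acts on it as the identity on $\pi$ and by
\begin{equation}\label{eq:tracks}
y_1\longmapsto\gamma_1^{-1}y_1\gamma_2 .
\end{equation}

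\begin{lemma}\label{basic}
We have the following.
\begin{itemize}
\item[(i)] The group $\B(c)$ maps isomorphically onto $\ker\delta\subset P_2(S_c)$.
\item[(ii)] The tracks give a surjection of $\B(c)$ onto $\Phi=\{(\gamma_1,\gamma_2)\mid[\gamma_1]=[\gamma_2]\}$. Its kernel is generated by the twists about the boundaries of the knobs containing $c$.
\item[(iii)] The stabilizer of $E$ in $\B(c)$ is $\Push(E)$, and $\B(c)$ is the normal closure of $\Push(E)$ in $\hB(c)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $a=[c]$. An element $f\in\hB(c)$ sends $u\in a^\perp$ to $u\pm(\delta(f)\cdot u)\,a$. A symplectic automorphism which is the identity on $a^\perp$ is a power of the transvection along $a$. Hence each braid in $\ker\delta$ has exactly one lift in $\I$, and the other braids have none.

(ii) The map $P_2(S_c)\to\pi\times\pi$ is onto. Its kernel is the normal closure of the loop of $p_1$ around $p_2$, and this loop is the image of $t_{\partial E}^{\pm1}$. Now apply (i).

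(iii) An element of $\hB(c)$ which preserves $E$ is the product of an element of $\Push(E)$ and a power of $t_c$. This gives the first claim. The tracks of $\Push(E)$ form the diagonal of $\pi\times\pi$, whose normal closure is $\Phi$. Since $t_{\partial E}\in\Push(E)$, the second claim follows from (ii).
\end{proof}

\subsection{Finite generation}\label{braids}
Assume $g\geq3$, and write $S=S_c$. By Bellingeri \cite[Theorem~1.1]{Bel}, the full braid group of $S$ on two strands is generated by the half twist $\sigma$ in $\Delta$ and by elements $u_r,v_r$ for $1\leq r\leq g-1$. In the latter, $p_2$ is fixed and $p_1$ runs along the loops of a standard system of generators of $\pi_1(S)$. For $w\in\{u_r,v_r\}$ set
\[
w'=\sigma^{-1}w\sigma^{-1},\qquad z=\sigma^2 .
\]
The elements $w$, $w'$ and $z$ generate $P_2(S)$. We have $\delta(w)=[w]$, $\delta(w')=-[w]$ and $\delta(z)=0$. The relations of \cite{Bel}, together with their conjugates by $\sigma$, give
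\begin{gather}
[w,w']=1,\label{eq:R2}\\
[w_s'z,\,w_r]=[w_s,\,zw_r']=1\qquad(s<r),\label{eq:R3}\\
u_r'v_r=v_ru_r'z,\qquad u_rv_r'=zv_r'u_r,\label{eq:R4}
\end{gather}
where $w_s\in\{u_s,v_s\}$ and $w_r\in\{u_r,v_r\}$. Note that \eqref{eq:R2} also says that $ww'$ commutes with $\sigma$.

\begin{proposition}\label{Bfg}
For $g\geq3$, the group $\B(c)$ is finitely generated.
\end{proposition}

\begin{proof}
By Lemma~\ref{basic}~(i) and Theorem~\ref{bns}, it is enough to show that $\chi=\xi\circ\delta$ belongs to $\BNS(P_2(S))$ for each nonzero $\xi\colon H_1(S)\to\R$. After changing the system of loops by a homeomorphism of $S$ fixing $\Delta$, we may assume that $\chi(u_1)\neq0$ and $\chi(u_2)\neq0$.

We apply Lemma~\ref{crit} to the following sequence. Start with $zu_2'$. Add $u_1$ and $v_1$, which commute with $zu_2'$. Add $u_1'$, which commutes with $u_1$. By \eqref{eq:R4}, the subgroup generated so far contains $z$, so we may add $u_1'z$. For $r\geq2$, add $u_r,v_r$, which commute with $u_1'z$, and add $zu_r',zv_r'$, which commute with $u_1$. Finally add $v_1'z$, which commutes with $u_2$. This sequence generates $P_2(S)$.
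\end{proof}

\begin{lemma}\label{cyclic}
Let $G\subset P_2(S)$ be the subgroup generated by $z$, by $v_1v_1'$, and by the elements $w,w'$ with $w\neq v_1$. Then $\ker\delta\subset G$.
\end{lemma}

\begin{proof}
Write $\ell=v_1$ and $m=\ell\ell'$. It is enough to show that $\ell$ normalizes $G$. Indeed, we then have $P_2(S)=G\langle\ell\rangle$, and no nonzero multiple of $[\ell]$ lies in $\delta(G)$.

Consider the subgroups $G^\pm=\{y\in G\mid\ell^{\pm1}y\ell^{\mp1}\in G\}$. By \eqref{eq:R2}, the element $m\in G$ commutes with $\ell$ and $\ell'$. Hence $m\in G^+\cap G^-$, and
\[
G^\pm=\{y\in G\mid \ell'^{\,\mp1}y\,\ell'^{\,\pm1}\in G\}.
\]
Let $w\in\{u_r,v_r\}$ with $r\geq2$. By \eqref{eq:R3}, the element $zw'$ commutes with $\ell$, and $\ell'(zwz^{-1})\ell'^{-1}=w$. Therefore
\[
zw'\in G^+\cap G^-,\qquad w\in G^+,\qquad zwz^{-1}\in G^- .
\]
Set $\alpha=zu_2'$, $\beta=zv_2'$ and $\nu=zv_2z^{-1}$. The relations \eqref{eq:R4} for $r=2$ give
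\[
z=\beta u_2^{-1}\beta^{-1}u_2\in G^+,\qquad z^{-1}=\alpha^{-1}\nu\alpha\nu^{-1}\in G^- .
\]
So $z$, and all the elements $w,w'$ with $r\geq2$, lie in $G^+\cap G^-$. For $r=1$, the relations \eqref{eq:R4} read $\ell^{-1}u_1'\ell=u_1'z$ and $\ell'u_1\ell'^{-1}=z^{-1}u_1$. Hence $u_1',u_1\in G^-$ and $u_1'z,\,z^{-1}u_1\in G^+$. We conclude that $G^+=G^-=G$.
\end{proof}

\subsection{Behavior under handle slides}

\begin{theorem}\label{slide}
Let $g\geq3$. Let $c_1,c_2,c_3$ be the boundary curves of a pair of pants $Y\subset\Sigma$ with connected complement. Then
\[
\B(c_3)\subset\big\langle\B(c_1),\B(c_2)\big\rangle .
\]
\end{theorem}

We fix such curves and write $\N_{12}=\langle\B(c_1),\B(c_2)\rangle$. The proof needs two lemmas.

The curves $c_1$ and $c_3$ become isotopic in $S_{c_2}$; call the resulting curve $\bar c$. Let $\mathcal S$ be the group of those $f\in\Stab(c_2)$ whose image $\bar f\in\M(S_{c_2})$ belongs to $\hB(\bar c)$.

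\begin{lemma}\label{lemS}
We have $\mathcal S\cap\I\subset\N_{12}$.
\end{lemma}

\begin{proof}
Choose a knob $E''\supset c_2$ disjoint from $c_1$, so that $S_{c_2}$ is obtained by replacing $E''$ by a disk. Let $f\in\mathcal S\cap\I$. The braid defining $\bar f$ can be chosen to avoid this disk. Hence there is $s\in\hB(c_1)$, supported outside $E''$, with $\bar s=\bar f$. It acts trivially on $H_1(E'')$, and it acts on the orthogonal complement as $\bar f$ does, that is, trivially. So $s\in\B(c_1)$ and $fs^{-1}\in\hB(c_2)\cap\I=\B(c_2)$.
\end{proof}

For a subsurface $W$ of genus $k\geq2$ with connected boundary, let $\Pi(W)\subset\I$ be the kernel of $\M(W)\to\M(\widehat W)$. Here $\widehat W$ is the closed surface obtained by capping $W$. The group $\Pi(W)$ is the fundamental group of the unit tangent bundle of $\widehat W$, with fiber $t_{\partial W}$.

\begin{lemma}\label{lemW}
If $W$ has genus two and contains $Y$, with $W\setminus Y$ connected, then $\Pi(W)\subset\N_{12}$.
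\end{lemma}

\begin{proof}
We have $t_{\partial W}\in\mathcal S\cap\I$. Choose disjoint knobs $E'\supset c_1$ and $E''\supset c_2$ in $W$. The group $\pi_1(\widehat W)$, based in the cap, is generated by nonseparating simple loops each of which avoids $E'$ or $E''$.

A loop avoiding $E'$ lifts to $t_\eta t_{\eta'}^{-1}$, where $\eta$ and $\eta'$ cut $W\setminus E'$ into two pairs of pants. One of them is adjacent to $\partial W$, and the other to $\partial E'$. Hence $t_\eta t_{\eta'}^{-1}\in\Push(E')\subset\B(c_1)$. Similarly, a loop avoiding $E''$ lifts to $\B(c_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slide}]
All triples $(c_1,c_2,c_3)$ as in the statement are equivalent under $\M$. So we may work with one model, which we describe in $S=S_{c_3}$ with the notation of Section~\ref{braids}.

Let $c_2$ be a curve parallel to $u_1$ which meets $v_1$ once, and which is disjoint from $\Delta$ and from the other loops. Let $W_0$ be a regular neighborhood of $\Delta\cup v_1\cup c_2$. It is a torus with one hole, and it corresponds to a subsurface $W\subset\Sigma$ of genus two. Choose an arc in $W_0$ from $p_2$ to $c_2$ whose interior avoids $c_2$ and the segment $[p_1,p_2]\subset\Delta$. Let $c_1$ be the band sum, along this arc, of $c_2$ and a small circle around $p_2$. Then $Y\subset W$, the complement $W\setminus Y$ is connected, and the segment $[p_1,p_2]$ crosses $c_1$ once.

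Let $\mathcal L\subset\hB(c_3)$ be generated by $t_{c_3}$ and by the lifts of the braids which move $p_1$ in the complement of $Y$ and fix $p_2$. Its elements preserve $c_1$ and $c_2$, so $\N_{12}\mathcal L$ is a group. Every lift of a braid in $S\setminus c_2$ lies in $\mathcal S$, and in particular $\mathcal L\subset\mathcal S$. We claim that $\N_{12}\mathcal L$ contains the lifts of the generators of the group $G$ of Lemma~\ref{cyclic}. Since $t_{c_3}\in\mathcal L$, it is enough to consider one lift of each.

The braids $z$ and $ww'$, for $w\neq v_1$, are braids in $S\setminus c_2$ and lie in $\ker\delta$. Their lifts to $\B(c_3)$ belong to $\N_{12}$ by Lemma~\ref{lemS}.

By van Kampen's theorem, $\pi_1(S\setminus(c_2\cup\{p_2\}),p_1)$ is generated by $z$ and by the loops in the complement of $Y$. Hence each $w\neq v_1$ lifts to $\N_{12}\mathcal L$, and then so does $w'$.

It remains to consider $v_1v_1'$. This braid commutes with $z$, so it preserves $\Delta$. By Lemma~\ref{basic}~(iii), its lift to $\B(c_3)$ belongs to $\Push(E)$, and it lies over the simple loop $v_1$. Up to a power of $t_{\partial E}\in\N_{12}$, this lift is therefore $(t_\gamma t_{\gamma'}^{-1})^{\pm1}$, where $\gamma$ and $\gamma'$ bound an annular neighborhood of $\Delta\cup v_1$ in $W_0$. The complement of this annulus in $W_0$ is a pair of pants bounded by $\gamma$, $\gamma'$ and $\partial W$. Thus $t_\gamma t_{\gamma'}^{-1}\in\Pi(W)\subset\N_{12}$ by Lemma~\ref{lemW}. This proves the claim.

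By Lemmas~\ref{cyclic} and~\ref{lemS} we obtain
\[
\B(c_3)\subset\N_{12}\mathcal L\cap\I=\N_{12}(\mathcal L\cap\I)=\N_{12}.\qedhere
\]
\end{proof}

\section{The handlebody Torelli group}\label{sec4}

If $D$ is a nonseparating meridian, then $\hB(D)\subset\Hb$. Indeed, an isotopy of two disks in the boundary of the handlebody cut along $D$ extends to this handlebody. Hence $\B(D)\subset\HI$.

\subsection{Finite generation}

\begin{theorem}\label{main}
For $g\geq3$ we have $\HI=\langle\B(D_1),\dots,\B(D_g)\rangle$. In particular, $\HI$ is finitely generated.
\end{theorem}

\begin{proof}
For a cut system $\D$, let $\N(\D)$ be generated by the groups $\B(D)$ with $D\in\D$. A handle slide replaces a curve $c_1\in\D$ by a curve $c_3$, where $c_1$, $c_3$ and some $c_2\in\D$ bound a pair of pants with connected complement. By Theorem~\ref{slide} and (H3), the group $\N=\N(\D)$ does not depend on $\D$. Thus $\N$ is normal in $\Hb$. It is finitely generated by Proposition~\ref{Bfg}. To prove that $\N=\HI$, we treat the two ends of \eqref{eq:ext} in turn.

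\medskip\noindent\emph{The quotient $\Hb_{0,1}/\Hb_{1,0}$.}
The group $\mathrm{IA}_g\subset\Aut(K/\bX)$ is generated by the automorphisms $y_i\mapsto y_j^{-1}y_iy_j$ and $y_i\mapsto y_i[y_j,y_k]$ which fix the other generators \cite{Mag}. By \eqref{eq:tracks} and Lemma~\ref{basic}~(ii), they are induced by elements of $\B(D_i)$. Hence $\HI=\N\cdot(\T\cap\I)$.

\medskip\noindent\emph{The subgroup $\Hb_{1,0}$.}
For a cut system $\D$, let $\T(\D)\subset\T$ be the image of the mapping class group of the planar surface obtained by cutting along $\D$. Call the $2g$ new boundary circles the \emph{feet}. The group $\T(\D)$ is generated by the twists about the curves of $\D$, which are central, and by the twists about the curves $e$ which enclose exactly two feet. It acts on $H$ through the abelian group $\mathrm{Sym}(g,\Z)$.

If the two feet come from the same curve $D$, then $e$ bounds a knob containing $D$, and $t_e\in\N$. If they come from distinct curves $D,D'$, we call $e$ a \emph{band sum} of $D$ and $D'$ and we set
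\begin{equation}\label{eq:ne}
n_e=t_et_D^{-1}t_{D'}^{-1}\in\hB(D)\cap\hB(D').
\end{equation}
This element acts on $H$ by $u\mapsto u\pm\big((u\cdot[D])[D']+(u\cdot[D'])[D]\big)$.

For $s\in\T(\D)$ we have $[s,n_e]\in\hB(D)\cap\I\subset\N$, so $\T(\D)\N/\N$ is abelian. If $e'$ is another band sum of the same pair, then one of the two elements $n_en_{e'}^{\pm1}$ lies in $\hB(D)\cap\I$. Therefore $\T(\D)\N/\N$ is generated by the twists about the curves of $\D$ and about one band sum for each pair, chosen arbitrarily. These $g(g+1)/2$ elements map to a basis of $\mathrm{Sym}(g,\Z)$. It follows that
\begin{equation}\label{eq:TD}
\T(\D)\cap\I\subset\N .
\end{equation}

Suppose that $\D'$ is obtained from $\D$ by a handle slide, with $c_1,c_2,c_3$ as above. Choose $c_1$ as the band sum of $c_3$ and $c_2$. For the other pairs in $\D'$, choose band sums outside the pair of pants. All these curves, and $c_3$ itself, can be made disjoint from $\D$. Hence $\T(\D')\subset\T(\D)\N$. By (H3), the group $\T(\D)\N$ does not depend on $\D$.

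Every meridian is disjoint from some cut system, so $\T\subset\T(\D)\N$ by (H1). Now \eqref{eq:TD} gives $\T\cap\I\subset\N$.
\end{proof}

\begin{remark}
The bound on the genus is sharp. By Mess \cite{Mes}, the abelianization of the Torelli group of the closed surface of genus two is free abelian on the set of splittings of $H$, and a separating twist maps to the splitting that it induces. By (H2), the separating meridians induce infinitely many splittings. So $\HI$ is not finitely generated for $g=2$.
\end{remark}

\subsection{The rational abelianization}

\begin{lemma}\label{sep}
Let $g\geq3$, and let $E$ be a knob bounded by a meridian. Then $t_{\partial E}$ vanishes in $H_1(\HI;\Q)$.
\end{lemma}

\begin{proof}
Let $W$ be a subsurface of genus $k\geq2$ bounded by a meridian. Then $\Pi(W)\subset\HI$, and $t_{\partial W}$ has order $2k-2$ in $H_1(\Pi(W);\Z)$. So $t_{\partial W}$ vanishes in $H_1(\HI;\Q)$.

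Choose such subsurfaces $W'\subset W$, of genus two and three, with $E\subset W\setminus W'$. Let $\Push_W\subset\HI$ be the group which pushes $E$ inside $W$. The element $t_{\partial W}t_{\partial W'}^{-1}\in\Push_W$ lies over a null-homologous loop. Hence
\[
t_{\partial W}t_{\partial W'}^{-1}\in t_{\partial E}^{\,e}\,[\Push_W,\Push_W]
\]
for some integer $e$, and it is enough to show that $e\neq0$.

Cap $\partial W$ with a disk. Then $\Push_W$ maps to the fundamental group of the unit tangent bundle of a closed surface of genus two, with fiber $t_{\partial E}$. The element $t_{\partial W}t_{\partial W'}^{-1}$ maps to $t_{\partial E}^{-1}$. Since the fiber has order two in homology, $e$ is odd.
\end{proof}

\begin{theorem}\label{abel}
For $g\geq3$, the map $\tau$ induces an isomorphism $H_1(\HI;\Q)\simeq U\otimes\Q$.
\end{theorem}

\begin{proof}
Let $M_i\subset H_1(\HI;\Q)$ be the span of the image of $\B(D_i)$. These subspaces span $H_1(\HI;\Q)$ by Theorem~\ref{main}. A knob which contains $D_i$ is bounded by a meridian. So $M_i$ is a quotient of $H_1(\Phi;\Q)$, by Lemmas~\ref{basic}~(ii) and~\ref{sep}. We have $\Phi\simeq[\pi,\pi]\rtimes\pi$, where $\pi$ is free of rank $2g-2$ and acts by conjugation. Hence
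\[
\dim M_i\leq\binom{2g-2}{2}+(2g-2)=\binom{2g-1}{2}.
\]
By Lemma~\ref{basic}~(iii) and \eqref{eq:bp}, the group $\tau(\B(D_i))$ is spanned by the elements $a_i\wedge(b_i+v)\wedge u$, with $u$ and $v$ in the span of the $a_k,b_k$ for $k\neq i$. It is therefore $a_i\wedge\ext^2H$, which has rank $\binom{2g-1}{2}$. So $\tau$ maps $M_i$ isomorphically onto $(a_i\wedge\ext^2H)\otimes\Q$.

We claim that for $i\neq j$
\begin{equation}\label{eq:overlap}
\tau\big(\B(D_i)\cap\B(D_j)\big)\supset a_i\wedge a_j\wedge H .
\end{equation}
Let $D_j'$ be a band sum of $D_j$ and $\partial E_i$. Then $t_{D_j}t_{D_j'}^{-1}t_{\partial E_i}$ lies in $\Push(E_i)$, and it becomes trivial in $S_{D_j}$. Its image under $\tau$ is $\pm a_i\wedge b_i\wedge a_j$. By symmetry we also obtain $a_j\wedge b_j\wedge a_i$.

Now let $u\in\{a_k,b_k\}$ with $k\neq i,j$. Let $s$ be the push of $E_i$ along a simple loop of class $u$ which avoids $D_j$. Let $n_e$ be as in \eqref{eq:ne} for the pair $D_i,D_j$. Since $s$ and $n_e$ preserve both $D_i$ and $D_j$, we have $[s,n_e]\in\B(D_i)\cap\B(D_j)$. Moreover
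\[
\tau([s,n_e])=\tau(s)-(n_e)_*\tau(s)=\pm\, a_i\wedge a_j\wedge u .
\]
This proves \eqref{eq:overlap}.

The group $U$ has a basis consisting of the monomials which contain at least one $a_i$. Send such a monomial to its preimage in $M_i$. By \eqref{eq:overlap}, this preimage does not depend on the choice of $i$. We obtain a section $U\otimes\Q\to H_1(\HI;\Q)$ of $\tau$ whose image contains every $M_i$. It is therefore an isomorphism.
\end{proof}

\section{The other terms of the double filtration}\label{sec5}

\subsection{The commutator subgroup}
Let $\Hb^+\subset\Hb$ be the subgroup acting on $A$ with determinant $1$. We call $f\in\HI$ \emph{full} if the $\Hb^+$-orbit of $\tau(f)$ spans $U\otimes\R$. Conjugation by $\Hb$ preserves this property.

\begin{lemma}\label{full}
Let $g\geq3$. If $\tau(f)=\pm\, a_i\wedge b_i\wedge b_j$ with $i\neq j$, then $f$ is full.
\end{lemma}

\begin{proof}
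We use (H2), and we go through the three bidegrees in turn. Signed permutations give all the elements $a_i\wedge b_i\wedge b_j$. For distinct $i,j,k$, the transformation $a_i\mapsto a_i+a_k$, $b_k\mapsto b_k-b_i$ then gives $a_k\wedge b_i\wedge b_j$. So the span of the orbit contains $A\otimes\ext^2B$. The transvections $b_j\mapsto b_j+a_j$ now give $\ext^2A\otimes B$, and then $\ext^3A$.
\end{proof}

A \emph{block} is a subsurface of genus two bounded by a meridian. All blocks are equivalent under $\Hb$. Let $\Hb(W)$ be the group of elements of $\Hb$ supported in the block $W$. For $1\leq j<g$, let $W_j$ be the standard block containing $E_j$ and $E_{j+1}$. Set
\[
\mathcal R=\langle\Hb(W_1),\dots,\Hb(W_{g-1})\rangle .
\]

\begin{lemma}\label{blocks}
For $g\geq3$, the group $\HI$ is generated by the subgroups $\Hb(W)\cap\I$ with $W\in\mathcal R\cdot W_1$.
\end{lemma}

\begin{proof}
The group $\mathcal R$ contains the half twists which exchange adjacent knobs. Hence the groups $\B(D_i)$ are conjugate under $\mathcal R$. Moreover, $\mathcal R\cdot W_1$ contains every block bounded by a curve in $\Sigma_0$ which encloses two holes.

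Join $E_1$ to $E_2,\dots,E_g$ by disjoint arcs in $\Sigma_0$. Regular neighborhoods give blocks $W_{1r}\in\mathcal R\cdot W_1$. Both $\Push(E_1)$ and the group which moves only $p_1$ are generated by elements supported in these blocks. Together with $t_{D_1}$ they generate $\hB(D_1)$, so $\hB(D_1)\subset\mathcal R$. We conclude by Lemma~\ref{basic}~(iii) and Theorem~\ref{main}.
\end{proof}

\begin{proposition}\label{comm}
For $g\geq4$, the group $[\HI,\HI]$ is finitely generated.
\end{proposition}

\begin{proof}
Consider the graph whose vertices are the full elements supported in a block, two of them being adjacent if they commute. By \eqref{eq:bp} and Lemma~\ref{full}, every block supports a vertex.

Since $g\geq4$, each block $W$ is disjoint from another block. Let $f_W$ be a vertex supported in the latter. It commutes with $\Hb(W)$. So the component $\mathcal C(W)$ of $f_W$ contains all the vertices supported in $W$, and it is invariant under $\Hb(W)$.

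Let $\gamma$ be the longitude of $E_{j+1}$. Choose disjoint bands on opposite sides of $\gamma$, one leading to $\partial E_j$ inside $W_j$ and the other leading to $\partial E_{j+2}$ inside $W_{j+1}$. The band sums $\gamma_-$ and $\gamma_+$ are disjoint. Hence $t_\gamma t_{\gamma_-}^{-1}$ and $t_\gamma t_{\gamma_+}^{-1}$ are adjacent vertices, and $\mathcal C(W_j)=\mathcal C(W_{j+1})$. As in Putman's argument \cite{Put}, this common component $\mathcal C$ is invariant under $\mathcal R$. It is therefore equal to $\mathcal C(W)$ for all $W\in\mathcal R\cdot W_1$.

By Theorem~\ref{main} and Lemma~\ref{blocks}, the group $\HI$ has a finite generating set in which each element commutes with a vertex of $\mathcal C$. Choose a finite connected subgraph of $\mathcal C$ containing one such vertex for each generator, and let $f_1,\dots,f_r$ be its vertices.

Let $\chi\colon\HI\to\R$ be a nonzero homomorphism. By Theorem~\ref{abel}, we have $\chi=\xi\circ\tau$ for a nonzero linear form $\xi$ on $U\otimes\R$. For each $i$, the function
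\[
h\longmapsto\chi(hf_ih^{-1})=\xi(h_*\tau(f_i))
\]
on $\Hb^+$ is a polynomial in the entries of $h_*$. It is not identically zero, because $f_i$ is full. The image $\mathrm{Sym}(g,\Z)\rtimes\mathrm{SL}(g,\Z)$ of $\Hb^+$ is generated by unipotent matrices, so its Zariski closure is irreducible. Hence there is $h\in\Hb^+$ at which none of these $r$ functions vanishes.

Order the $f_i$ so that each one after the first is adjacent to an earlier one, and list the generators after them. Lemma~\ref{crit} shows that $f\mapsto\chi(hfh^{-1})$ belongs to $\BNS(\HI)$. So does $\chi$, and Theorem~\ref{bns} applies.
\end{proof}

\subsection{The terms with $m=0$}
We go further down by means of the following general fact. It compares a quadratic growth with a linear one.

\begin{lemma}\label{descent}
If a group $G$ and its commutator subgroup are finitely generated, then $\Gamma_kG$ is finitely generated for every $k$.
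\end{lemma}

\begin{proof}
Suppose that $L=\Gamma_kG$ is finitely generated for some $k\geq2$. Let $\chi\colon L\to\R$ be a nonzero homomorphism vanishing on $\Gamma_{k+1}G\supset[L,L]$. By Theorem~\ref{bns}, it is enough to show that $\chi\in\BNS(L)$.

The map $\chi$ is invariant under conjugation by $G$. The pairing $(x,y)\mapsto\chi([x,y])$ on $G\times\Gamma_{k-1}G$ is additive in each variable and nonzero. Choose $x,y$ with $\chi([x,y])>0$.

Fix a finite symmetric generating set of $L$. Define the \emph{depth} $d(w)$ of a word $w$ to be the maximum of $-\chi$ on its prefixes. Let $\alpha$ be the conjugation by one of $x^{\pm1},y^{\pm1}$, and choose a word for the image of each generator under $\alpha$. Substituting these words in $w$ gives a word for $\alpha(w)$. Since $\chi\circ\alpha=\chi$, its depth is at most $d(w)+C$, for a constant $C$ independent of $w$ and $\alpha$.

Set $t=[x^j,y^j]$, with $j$ so large that
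\[
\chi(t)=j^2\chi([x,y])>4jC .
\]
Let $q\in L$ with $\chi(q)\geq0$, and represent $q$ by a word $w$. The conjugation by $t^{-i}$ is a composition of $4ij$ automorphisms $\alpha$ as above. So $t^{-i}qt^i$ is represented by a word of depth at most $d(w)+4ijC$. Read from the vertex $t^i$, this word is a path to $qt^i$ along which
\[
\chi\geq i\big(\chi(t)-4jC\big)-d(w).
\]
For large $i$ this bound is nonnegative. Add $t$ to the generating set. Then $1$ is joined to $t^i$, and $q$ is joined to $qt^i$, by paths along which $\chi\geq0$. Hence $\chi\in\BNS(L)$.
\end{proof}

\begin{theorem}\label{row}
Let $g\geq4$ and $n\geq1$. Every subgroup of $\HI$ which contains $\Gamma_n\HI$ is finitely generated. In particular, $\Hb_{0,n}=\Hb\cap J_n\M$ is finitely generated.
\end{theorem}

\begin{proof}
The group $\Gamma_n\HI$ is finitely generated by Theorem~\ref{main}, Proposition~\ref{comm} and Lemma~\ref{descent}. The quotient $\HI/\Gamma_n\HI$ is finitely generated and nilpotent, so all its subgroups are finitely generated. Finally, $\Gamma_n\HI\subset\Hb_{0,n}$ by \eqref{eq:filt}.
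\end{proof}

The remaining term $\Hb_{0,0}=\Hb$ is finitely generated, by Suzuki \cite{Suz} or by Theorem~\ref{main} and (H2).

\begin{corollary}
The handlebody Torelli group of the closed surface $\partial V$ is finitely generated for $g\geq3$. For $g\geq4$, so is the intersection of the handlebody group of $\partial V$ with each term of the Johnson filtration.
\end{corollary}

\begin{proof}
Capping $\partial\Sigma$ maps $\HI$ onto the handlebody Torelli group of $\partial V$. The preimage in $\HI$ of the $n$-th Johnson term contains $\Gamma_n\HI$.
\end{proof}

\subsection{The terms with $m\geq1$}

\begin{theorem}\label{column}
Let $g\geq2$, $m\geq1$ and $n\geq0$. Then $H_1(\Hb_{m,n};\Q)$ is infinite-dimensional. In particular, $\Hb_{m,n}$ is not finitely generated.
\end{theorem}

\begin{proof}
We use a Johnson homomorphism in the direction of $\bX$. Killing $x_1$ and $y_1$ gives a map $K\to\pi=\pi_1(S_{D_1})$. It sends $\bX$ onto the normal closure $X'$ of $x_2,\dots,x_g$.

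For $h\in\Hb_{m,n}$ we have $[h,y_1]\in\Gamma_m\bX$. Let $\lambda(h)$ be the image of this element in $L_m=\Gamma_mX'/\Gamma_{m+1}X'$. By (H1), the group $\Hb_{m,n}\subset\T$ acts trivially on $\Gamma_m\bX/\Gamma_{m+1}\bX$. So $\lambda$ is a homomorphism, and we show that its image has infinite rank.

For $k\geq1$ and $l\geq0$, let $R_{k,l}$ be the group of those $\gamma\in\pi$ such that some element of $\B(D_1)\cap\Hb_{k,l}$ has tracks $(\gamma,1)$. By Lemma~\ref{basic}~(ii), formula \eqref{eq:tracks} and Proposition~\ref{leading}, we have $[X',\pi]\subset R_{1,0}$. The group $\Push(E_1)\subset\Hb_{0,1}$ realizes all the tracks $(\eta,\eta)$. Hence $R_{k,l}$ is normal in $\pi$, and \eqref{eq:filt} gives
\[
[R_{k,l},R_{1,0}]\subset R_{k+1,l},\qquad[\pi,R_{k,l}]\subset R_{k,l+1}.
\]
By \eqref{eq:tracks}, the image of $\lambda$ contains the image of $R_{m,n}$ in $L_m$.

Let $F'=\pi/X'$, which is free on $y_2,\dots,y_g$. The abelianization of the free group $X'$ is a free $\Z[F']$-module. So $L_m$ embeds in its $m$-th tensor power, which is again a free $\Z[F']$-module. The image of $[X',\pi]$ in the abelianization of $X'$ has infinite rank. Hence $\Gamma_m[X',\pi]\subset R_{m,0}$ contains an element with nonzero class $\theta\in L_m$. The image of $\lambda$ then contains the $\Z[F']$-submodule generated by $(y_2-1)^n\theta$. This element is nonzero, so the submodule has infinite rank.
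\end{proof}

For $g\geq3$, one case is not covered by Theorems~\ref{main}, \ref{row} and~\ref{column}. By Lemma~\ref{descent}, it would be settled by a positive answer to the following question.

\begin{question}
Is $[\HI,\HI]$ finitely generated for $g=3$?
\end{question}

\end{document}
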